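\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\Be}{\mathcal{B}}

\begin{document}
\title{The longest cycle of the giant component:\\ scaling limit and fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the circumference (the length of the longest cycle) of the Erd\H{o}s--R\'enyi graph process on $n$ vertices at time $c/n$. For every $c>1$ we show that it is within $n^{o(1)}$ of the value of a linear program. We deduce that the circumference divided by $n$ converges to a constant given by an explicit variational formula; the existence of this limit was previously known for $c\ge 20$. The fluctuations are of order exactly $\sqrt n$ for every $c>1$. They are jointly Gaussian at all times at which the variational problem has a unique solution, and we prove uniqueness for $c$ close to $1$ and for $c\geq 6$. In the barely super-critical regime ($c=1+\epsilon$ with $\epsilon\to0$ and $n\epsilon^3\to\infty$) we prove that the circumference is asymptotic to $\big(\frac34+\frac{\pi}{2\sqrt3}\big)\epsilon^2n$.
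\end{abstract}

\section{Introduction and main results}

Give each pair of elements of $\{1,\dots,n\}$ an independent exponential clock of rate $1$, and let $\mathcal G^{(n)}(t)$ be the graph formed by the pairs whose clocks have rung by time $t$. For bounded $c$, the law of $\mathcal G^{(n)}(c/n)$ is within $o(1)$ in total variation of that of the Erd\H{o}s--R\'enyi graph $\mathrm{ER}(n,c/n)$.

The \emph{circumference} $L(G)$ of a graph $G$ is the length of its longest cycle. We write $L_n(c)=L(\mathcal G^{(n)}(c/n))$, and w.h.p.\ stands for ``with probability tending to one''.

\subsection{Long cycles in the super-critical regime}

For $c>1$ the giant component has about $\rho n$ vertices, where $\rho=\rho(c)>0$ solves $1-\rho=\e^{-c\rho}$. Ajtai, Koml\'os and Szemer\'edi \cite{AKS} proved that $L_n(c)$ is then also of order $n$, and Frieze \cite{Frieze86} showed that a longest cycle misses a fraction $(1+o(1))c\e^{-c}$ of the vertices as $c\to\infty$. The convergence of $L_n(c)/n$ was established much later, by Anastos and Frieze \cite{AF} for large $c$ and by Anastos \cite{An23} for $c\ge20$. In the latter range, Anastos, Erde, Kang and Pfenninger \cite{AEKP} proved a central limit theorem.

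These proofs describe a longest cycle by means of small obstructions surrounding a well connected core, which is available only when $c$ is large. As far as we know, for $1<c<20$ even the convergence of $L_n(c)/n$ was open. Marinari and Semerjian \cite{MS} studied the question by the non-rigorous cavity method.

\subsection{Long cycles in the barely super-critical regime}

Let $c=1+\epsilon$, where $\epsilon\to0$ and $n\epsilon^3\to\infty$. {\L}uczak \cite{Luczak} proved that $L_n(c)/(\epsilon^2n)$ lies asymptotically between $4/3$ and $15/8$. Kemkes and Wormald \cite{KW} lowered the upper bound to $1.739$, and Anastos \cite{An22} raised the lower bound to $1.581$.

\subsection{Motivation and main results}

The size of the giant component is understood as a process in $c$. Enriquez, Faraud and Lemaire \cite{EFL} found its Gaussian limit. Corujo, Lemaire and Limic \cite{CLL} recovered this limit from an exact encoding of the component sizes, extended it to the barely super-critical regime, and proposed the surplus, which counts independent cycles, as a next target. We consider the longest cycle in the same two regimes. No exact encoding is known for it, and we use a linear program instead.

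Define the \emph{fractional circumference} $M(G)$ as the maximum of $\sum_ex_e$ over all non-negative $(x_e)_{e\in E(G)}$ such that, at every vertex $v$,
\[
\sum_{e\ni v}x_e\le2\qquad\text{and}\qquad x_e\le\sum_{e'\ni v,\ e'\ne e}x_{e'}\quad\text{for all }e\ni v.
\]
Clearly $L(G)\le M(G)$. Put $M_n(c)=M(\mathcal G^{(n)}(c/n))$.

\begin{theorem}[Approximation]\label{thm:approx}
For every $c>1$ and $\eta>0$, w.h.p.\ $L_n(c)\ge M_n(c)-n^\eta$.
\end{theorem}

To describe the limit, set
\[
\lambda=c\rho,\qquad d=c\e^{-\lambda}=c-\lambda\in(0,1),\qquad \chi(u)=(1+u)\e^{-u},
\]
and consider the planar map $\Theta:(a,b)\mapsto(a',b')$ given by
\begin{equation}\label{eq:map}
a=c\big(\chi(b)-\e^{-a'}\big),\qquad b'=cb\,\e^{-a'}.
\end{equation}
A \emph{ladder} is a non-increasing sequence $g=(g_j)_{j\in\mathbb Z}$, with limit $\lambda$ at $-\infty$ and $0$ at $+\infty$, such that
\[
\Theta(g_{-j-1},g_j)=(g_{-j-3},g_{j+2})\qquad\text{for all }j\ge-1.
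\]
A ladder consists of the orbits of $(g_0,g_{-1})$ and $(g_{-1},g_0)$, so it is determined by two numbers. Define
\[
\Psi_c(g)=\rho+\frac12\sum_{j\in\mathbb Z}\Big(1-\e^{-g_j}-\frac{g_j}c-\frac{g_jg_{-j-1}}{2c}\Big).
\]

\begin{theorem}[Super-critical case, first order]\label{thm:lln}
For every $c>1$ the function $\Psi_c$ attains a minimum $f(c)$ on the set of ladders, and $L_n(c)/n\to f(c)$ in probability.
\end{theorem}

Let $\mathcal U$ be the set of $c>1$ for which exactly one ladder attains the minimum.

\begin{theorem}[Super-critical case, fluctuations]\label{thm:clt}
Let $X_n(c)=(L_n(c)-\E M_n(c))/\sqrt n$.
\begin{enumerate}
\item[(i)] For every $c>1$ the sequence $(X_n(c))_n$ is tight, and none of its subsequential limits is constant.
\item[(ii)] The finite-dimensional distributions of $(X_n(c),\,c\in\mathcal U)$ converge to those of the Gaussian process
\[
X(c)=\sum_T\frac{\varphi_c(T)}{\sqrt{\operatorname{aut}(T)}}\,B_T\big(c^{|T|}\big).
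\]
Here $T$ runs over unlabelled trees with $|T|\ge1$ edges, the $B_T$ are independent standard Brownian motions, and $\varphi_c(T)$ is defined in \eqref{eq:phi}.
\item[(iii)] There is $\epsilon_0>0$ such that $\mathcal U\supset(1,1+\epsilon_0)\cup[6,\infty)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Barely super-critical case]\label{thm:barely}
Let $\kappa=\frac34+\frac\pi{2\sqrt3}\approx1.657$. Then $f(1+\epsilon)\sim\kappa\epsilon^2$ as $\epsilon\downarrow0$. Moreover, if $\epsilon_n\to0$ and $n\epsilon_n^3\to\infty$, then $L_n(1+\epsilon_n)/(\epsilon_n^2n)\to\kappa$ in probability.
\end{theorem}

Section \ref{S:lp} presents the linear program and proves Theorem \ref{thm:approx}. Section \ref{S:sc} proves Theorem \ref{thm:lln} and parts (i) and (ii) of Theorem \ref{thm:clt}. Section \ref{S:bsc} treats $c$ close to $1$, and the appendix treats $c\ge6$.

\subsection{Conclusions and perspectives}

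The first order of the circumference is now known in both regimes, but our description of the fluctuations is not complete. We have not proved that $[1+\epsilon_0,6)\subset\mathcal U$, so in this range Gaussianity is reduced to a deterministic question about the map \eqref{eq:map}. We also do not prove tightness in the Skorokhod topology, or a central limit theorem in the barely super-critical regime.

Several ingredients are borrowed. Patching an optimal cycle cover with few cycles is the strategy of Karp \cite{Karp} and Frieze \cite{Frieze04} for the travelling salesman problem, and we patch with the rotations of P\'osa \cite{Posa}. Our recursion is a zero-temperature form of the cavity equations of \cite{MS}. We treat it in the spirit of Aldous \cite{Aldous} and of Bordenave, Lelarge and Salez \cite{BLS}, after a perturbation similar to the pinning of Montanari \cite{Montanari}. The fluctuations are obtained from the orthogonal decomposition of Janson \cite{Janson}. Unlike the central limit theorems of Cao \cite{Cao} for optimization problems, ours does not require the effect of an edge to be approximable by a local function.

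\section{The fractional circumference and the kernel}\label{S:lp}

\subsection{Extreme points and prices}

A \emph{network} is a finite multigraph with real edge weights $w_e$, whose vertices may also carry \emph{sinks}. A sink is an unpaired half-edge $s$ with a real price $\pi_s$. Degrees count all half-edges. A \emph{state} of a vertex is a set of zero or two of its half-edges. A vector $x$ indexed by half-edges is \emph{feasible} if it takes the same value $x_e$ on both halves of each edge $e$, and if at each vertex it is a convex combination of indicators of states. Let
\[
M(G)=\max_{x\text{ feasible}}\Big(\sum_ew_ex_e+\sum_s\pi_sx_s\Big).
\]
For unit weights and no sinks this agrees with the earlier definition.

A \emph{price vector} $p$ satisfies $p_h+p_{\bar h}=w_e$ for each edge $e=\{h,\bar h\}$, and $p_s=\pi_s$ for each sink. Writing $p(I)=\sum_{h\in I}p_h$, linear programming duality gives
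\begin{equation}\label{eq:dual}
M(G)=\min_p\sum_v\ \max_{I\text{ state of }v}p(I).
\end{equation}
A feasible $x$ and a price vector $p$ are both optimal if and only if, at each vertex, $x$ is a convex combination of states maximizing $p(I)$.

Let $P_v$ be the largest $|p_h|$ at $v$ for an optimal $p$, and let $W_v$ be the largest modulus of a weight or sink price at $v$. Suppose that $G'$ is obtained from $G$ by deleting and adding edges, sinks and vertices, and let $X$ be the set of vertices that receive a new half-edge. Keeping the old prices and splitting the new weights equally, we get
\begin{equation}\label{eq:transfer}
M(G')\le M(G)+2\sum_{v\in X}\big(P_v(G)+W_v(G')\big).
\end{equation}

\begin{lemma}[Extreme points]\label{lem:extreme}
\begin{enumerate}
\item[(i)] At an extreme feasible point $x$, every sink has value $0$ or $1$. The edges with $0<x_e<1$ have value $1/2$ and form vertex-disjoint cycles, called \emph{half-cycles}. At a vertex of a half-cycle, $x$ is the midpoint of two states that differ exactly on the two half-edges of the half-cycle. Call the vertex a \emph{swap} if each of these states contains one of the two. Every half-cycle has an odd number of swaps.
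\item[(ii)] For Lebesgue-almost all sink prices, all optimal $x$ agree on the sinks, and deleting one sink changes the value of at most one other sink.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be feasible, and let $n_v$ be the number of its fractional coordinates at $v$. The smallest face of the polytope of $v$ containing $x$ is spanned by the states maximizing some linear function. The pairs among these states are either all pairs from one set of half-edges, or all pairs consisting of a fixed half-edge and a member of one set. The empty state may be present too. Inspecting these cases shows that if $n_v>0$, then $n_v\ge2$ and the face has dimension at least $n_v-1$. If $n_v=2$, the face is a segment on which the two coordinates are either equal or have sum $1$.

Suppose that $x$ has $A$ fractional edges and $S$ fractional sinks, so that $\sum_v n_v=2A+S$. The smallest face of the feasible polytope containing $x$ has dimension at least
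\[
\sum_{v:\,n_v>0}(n_v-1)-A\ \ge\ \sum_v\frac{n_v}2-A=\frac S2.
\]
At an extreme point, therefore, $S=0$ and $n_v\in\{0,2\}$ for all $v$. A fractional cycle with an even number of swaps would leave a free parameter, and an odd number forces the value $1/2$. This proves (i).

The same bound shows that at most two sinks change along an edge of the polytope. For almost all prices, the best set of sinks containing a given sink $s$ (if there is one) and the best set not containing $s$ are unique. Adjust $\pi_s$ until they tie. The optimal face then has an edge joining these two sets, so they differ in at most one sink other than $s$.
\end{proof}

\begin{lemma}[Control of the prices]\label{lem:prices}
If all degrees are at least $3$, then for every optimal $p$ and every $k\ge1$,
\[
\sum_vP_v^k\le C_k\sum_v\big(W_v^{2k}+\deg(v)^{2k+1}\big).
\]
\end{lemma}

\begin{proof}
Put $q_h=p_h-w_e/2$ for $h\in e$, and $q_s=0$ for sinks. Let $\phi_k(t)=\operatorname{sign}(t)|t|^k$. At a vertex $v$ of degree $D$, order the values as $q_1\ge\dots\ge q_D$, and let $Q_v=\max_j|q_j|$ and $a_k(v)=(\phi_k(q_1)+\phi_k(q_2))^+$. Then
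\begin{equation}\label{eq:Q}
Q_v^k\le Da_k(v)-\sum_j\phi_k(q_j).
\end{equation}
If $q_2\ge0$, this holds term by term in the sum $\sum_j(a_k(v)-\phi_k(q_j))$. If $q_2<0$, the right-hand side is at least $a_k(v)+|q_D|^k$ because $D\ge3$, and this is at least $Q_v^k$.

When $a_k(v)>0$, the ratio $a_k(v)/\big((q_1+q_2)q_1^{k-1}\big)$ lies in $[1/2,k]$. Distinguishing between $q_1\ge D^2$ and $q_1<D^2$, we get
\begin{equation}\label{eq:a}
Da_k(v)\le2k\,a_{k+1/2}(v)+2D^{2k+1}.
\end{equation}
Let $l=k+1/2$. A state maximizing $p(I)$ also maximizes $\sum_{h\in I}\phi_l(p_h)$, and $|p_h-q_h|\le W_v$. So an optimal $x$ satisfies
\[
a_l(v)\le\sum_{h\text{ at }v}x_h\phi_l(q_h)+4l\,W_v(Q_v+W_v)^{k-1/2}.
\]
Since $q_{\bar h}=-q_h$, both $\sum_h\phi_k(q_h)$ and $\sum_hx_h\phi_l(q_h)$ vanish. Summing \eqref{eq:Q}, \eqref{eq:a} and the last display over $v$ gives
\[
\sum_vQ_v^k\le C_k\sum_vW_v(Q_v+W_v)^{k-1/2}+2\sum_v\deg(v)^{2k+1}.
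\]
We conclude by Young's inequality and $P_v\le Q_v+W_v$.
\end{proof}

The \emph{kernel} of a network is obtained by repeatedly deleting vertices of degree at most one, discarding the components that have no vertex of degree at least three, and suppressing vertices of degree two. Weights are added along the suppressed paths. Deletion and suppression do not change $M$.

\begin{lemma}\label{lem:moments}
Let $G$ be an Erd\H{o}s--R\'enyi graph with mean degree tending to $c>1$. Add at most $n$ sinks at independent uniform vertices, with independent standard Gaussian prices. There is an optimal price vector with $\E\sum_vP_v^k=O(n)$ for every $k$, locally uniformly in $c$.
\end{lemma}

\begin{proof}
Start from an optimal price vector of the kernel. Extend it along each suppressed path so that the two prices at each inner vertex have sum zero. Use prices $1/2$ on discarded cycles, and propagate from one end on discarded paths between two sinks. Then reinsert the deleted vertices in reverse order, giving a new half-edge at an existing vertex $v$ the price $-P_v$. This changes no term of \eqref{eq:dual}, so the resulting vector is optimal.

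Call a component of $G$ minus the kernel vertices a \emph{cluster}. In a cluster, $P_v$ is at most the sum of its size, the moduli of its sink prices, and the values $P_u$ of the at most two adjacent kernel vertices. By Lemma \ref{lem:prices} and Young's inequality, it suffices to show that the expected number of clusters of size $s$ is $O(n\e^{-\gamma s})$ for some $\gamma>0$.

A cluster has at most one cycle, and at most two edges leave it. By Cayley's formula the expected number is at most $Cns^C\e^{sh(s/n)+o(s)}$, where
\[
h(t)=\log c-c\Big(1-\frac t2\Big)-\frac{1-t}t\log(1-t)\le\sum_{j\ge1}\frac{t^j}j\Big(2^{-j}-\frac1{j+1}\Big).
\]
The inequality comes from maximizing over $c$. Thus $h<0$ on $(0,1]$, and $h(0)=\log c+1-c<0$.
\end{proof}

By \eqref{eq:transfer} and symmetry, adding a bounded number of edges, or of sinks with price zero, at prescribed vertices increases $M$ by an amount whose moments are all bounded. In particular $\operatorname{Var}M_n(c)=O(n)$, by the Efron--Stein inequality.

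\subsection{From the linear program to a single cycle}

A \emph{random kernel} is a configuration multigraph, that is, a uniform pairing of half-edges, with independent weights $\ell_e$ such that $\PP(\ell_e=j)=(1-d)d^{j-1}$ for $j\geq1$. We write $N$ for its number of vertices and assume that
\begin{equation}\label{eq:D}
\min_v\deg(v)\ge3,\qquad\sum_v\e^{\deg(v)}\le C_0N,\qquad\#\{v:\deg(v)=3\}\ge N/C_0.
\end{equation}
We use the following description of the giant component.

\begin{thm}[Ding, Lubetzky and Peres \cite{DLP}; Ding, Kim, Lubetzky and Peres \cite{DKLP}]
Let either $c>1$ be fixed, or $c=1+\epsilon$ with $\epsilon\to0$ and $n\epsilon^3\to\infty$. Let $\Lambda$ be Gaussian with mean $c-d$ and variance $1/n$ in the first case, $1/(\epsilon n)$ in the second. Take $n$ independent Poisson$(\Lambda)$ variables and keep those that are at least $3$, conditioned on having an even sum. Form the random kernel with these degrees, replace each edge $e$ by a path of length $\ell_e$, and attach an independent Poisson$(d)$ Galton--Watson tree to each vertex. Every graph property that holds w.h.p.\ for the result holds w.h.p.\ for the largest component of $\mathrm{ER}(n,c/n)$.
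\end{thm}

These degrees satisfy \eqref{eq:D} w.h.p. For fixed $c>1$, the total length of the cycles outside the giant component is tight. Theorem \ref{thm:approx} therefore follows from the next statement, in which $L$ denotes the largest weight of a cycle.

\begin{proposition}\label{prop:kernel}
Fix $C_0$, $d\in(0,1)$ and $\eta\in(0,1/2)$. As $N\to\infty$, w.h.p.\ a random kernel $\K$ satisfies $L(\K)\ge M(\K)-N^\eta$.
\end{proposition}

A \emph{system} is a union of vertex-disjoint paths and cycles, each with at least one edge. Its \emph{rank} is twice the number of cycles plus three times the number of paths. A multigraph is \emph{$\delta$-sparse} if every set of $s\le\delta N$ vertices spans at most $1.04s$ edges.

\begin{lemma}[Few paths and cycles]\label{lem:few}
W.h.p.\ a random kernel $\K$ contains a system of rank at most $N^{\eta/3}$ and weight at least $M(\K)-N^{\eta/2}$.
\end{lemma}

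\begin{lemma}[Moving an endpoint]\label{lem:rotate}
Let $\Sy$ be a system in a $\delta$-sparse multigraph with $N$ vertices and minimum degree at least $3$, and let $v_0$ be an endpoint of a path of $\Sy$. Call a system \emph{close} to $\Sy$ if it contains all but $C\log N$ edges of $\Sy$, where $C$ is a suitable absolute constant. Then one of the following holds.
\begin{enumerate}
\item[(a)] Some close system has smaller rank.
\item[(b)] For at least $\delta N/6$ vertices $u$, some close system of the same rank has the same endpoints as $\Sy$, except that $v_0$ is replaced by $u$.
\end{enumerate}
\end{lemma}

We first deduce the proposition. The two lemmas are proved in Section \ref{S:lemmas}.

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
By \eqref{eq:D} and Jensen's inequality, any $s$ vertices carry at most $D=s\log(C_0N/s)$ half-edges. With $t=\lfloor1.04s\rfloor+1$, the probability that some $s$ vertices span $t$ edges is at most $(\e N/s)^s(\e D^2/(tN))^t$. Summing over $s\le\delta N$, for a small $\delta=\delta(C_0)$, shows that a random kernel is $\delta$-sparse with probability $1-O(N^{-1/2})$. A configuration multigraph of minimum degree $3$ satisfying \eqref{eq:D} is also connected w.h.p.\ \cite[Chapter 4]{vdH}.

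Let $m=\lceil N^{\eta/2}\rceil$, and let $\K_0$ be a random kernel with $2m$ fewer vertices of degree $3$ than $\K$. To obtain $\K_{i+1}$ from $\K_i$, choose two distinct edges uniformly, subdivide both, and join the two new vertices. One half of each subdivided edge keeps the old weight, and the other three new edges get fresh weights.

Apply this operation to a uniform pairing and relabel at random. The resulting law has a density proportional to the number of edges at which the operation can be undone. This number has mean of order $N$ and variance $O(N)$, since switching two edges changes it by $O(1)$. So $\K_i$ is within $O(mN^{-1/2})$ of a random kernel in total variation. It follows that we may replace $\K$ by $\K_m$. It also follows that w.h.p.\ all the $\K_i$ are connected and $\delta$-sparse, with weights at most $\log^2N$. By \eqref{eq:transfer} and Lemma \ref{lem:prices} with large $k$, w.h.p.\ $M(\K_m)\le M(\K_0)+N^\eta/2$.

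Start from the system given by Lemma \ref{lem:few} in $\K_0$, and carry it through the subdivisions. We claim that, as long as it is neither empty nor a single cycle, each step lowers its rank with probability bounded below, at the cost of $O(\log N)$ edges.

If the system has no path, take a shortest path joining two of its cycles and delete one edge of each of these cycles. This turns them into one path and lowers the rank. Otherwise apply Lemma \ref{lem:rotate} to one endpoint, and then to another endpoint in each resulting system. Either the rank drops, or we find of order $N^2$ pairs $(u,v)$ that are endpoints of a system of the same rank, obtained at the cost of $O(\log N)$ edges. For each pair choose two distinct unused edges, one at $u$ and one at $v$. There are $O(N)$ edges in total, so with probability bounded below the next operation selects such a pair of edges. It then joins $u$ to $v$, which lowers the rank. This proves the claim.

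Since $m\gg N^{\eta/3}$, w.h.p.\ we end with at most one cycle and no path, having lost weight $O(N^{\eta/3}\log^3N)$.
\end{proof}

\subsection{Proof of Lemmas \ref{lem:few} and \ref{lem:rotate}}\label{S:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:few}]
Use the weights $w_e=\ell_e+N^{-2}\xi_e$, where the $\xi_e$ are independent with density $\frac12\e^{-|\xi|}$. W.h.p.\ this changes the value of every system and every feasible vector by less than $1$. The optimal $x$ is now almost surely unique, and so it is extreme. Fix a measurable choice of optimal $p$ and put $R=N^{\eta/10}$. By Lemma \ref{lem:prices}, the event $\mathcal E$ that all $|p_h|$ and $|\xi_e|$ are at most $R/2$ has probability $1-O(N^{-2})$.

\emph{Step 1: there are few half-cycles.} The prices of the two half-edges of a half-cycle at a vertex are equal at a swap, and opposite otherwise. Since the number of swaps is odd, these equations and $p_h+p_{\bar h}=w_e$ determine the prices along the half-cycle. The solution has the form
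\[
p_h=\tfrac12w_e+\tfrac12\sum_{e'\ne e}\pm w_{e'}\qquad(h\in e),
\]
where $e'$ runs over the half-cycle. Write $p_h=p'_h+N^{-2}p''_h$, where $p'_h\in\frac12\mathbb Z$ and $p''_h$ are given by the same formula with $\ell$ and $\xi$ in place of $w$. The \emph{class} of $h$ is $(p'_h,\lfloor p''_h\rfloor)$.

With suitable signs, $p''$ changes by $\pm\xi_e$ across each edge and returns to its opposite after one turn. So on $\mathcal E$ every half-cycle contains a half-edge with $|p'_h|,|p''_h|\le R$. There are $O(R^2)$ classes of such half-edges.

Fix a class, and let $N_j$ count the half-cycles whose number of half-edges in this class lies in $[2^j,2^{j+1})$. Take half-edges $h_1,h_2,h_3$ of the class on three distinct such half-cycles, and let $(\ell_i,\xi_i)$ be the data of the edge $\{h_i,\bar h_i\}$. Replace these three edges by the edges $\{h_i,\bar h_{i+1}\}$, with indices modulo $3$, carrying the data
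\[
\big(\ell_{i+1},\ \xi_{i+1}+p''_{h_i}-p''_{h_{i+1}}\big).
\]
The same $x$ is feasible and the same $p$ is a price vector, so both remain optimal. The three half-cycles merge into one, with an odd number of swaps and with unchanged $p'$ and $p''$.

For a fixed pairing and fixed $\ell$, $x$ and $h_1,h_2,h_3$, the map on $\xi$ is linear. It sends $\xi_{i+1}$ to $(\xi_i+\xi_{i+1})/2$ plus a function of the unchanged coordinates, so its determinant is $1/4$. It moves three coordinates by less than $1$, so it changes the density by a factor at most $\e^3$. Finally, the operation can be undone given $h_1,h_2,h_3$. Counting triples before and after gives
\[
\E\big[N_j(N_j-1)(N_j-2)\big]\le4\e^3\cdot6^3\,\E[N_{j+1}+N_{j+2}].
\]
Choosing $j$ to maximize $\E N_j$ and using Jensen's inequality, we get $\max_j\E N_j=O(1)$. Hence the expected number of half-cycles is $O(R^2\log N)$.

\emph{Step 2: rounding.} On each half-cycle, give the value $1$ to the half-edge $h$ with least label. Go around the half-cycle, choosing at each vertex the one of its two states that agrees with the previous choice. We arrive at $\bar h$ with the value $0$, and we discard $h$. This produces a system $\Sy$ with at most one endpoint for each half-cycle. Every chosen state maximizes $p(I)$, so the weight of $\Sy$ is $M$ minus the sum of the prices of the discarded half-edges. It remains to count the cycles of $\Sy$.

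\emph{Step 3: $\Sy$ has few cycles.} Call $h$ \emph{full} if $x_h=1$. Every cycle of $\Sy$ contains a full half-edge. Now let $N_j$ count the cycles of $\Sy$ whose number of full half-edges lies in $[2^j,2^{j+1})$. Take full half-edges $h_1,h_2$ on two distinct such cycles, with $\lfloor p_{h_1}\rfloor=\lfloor p_{h_2}\rfloor$, and let $w_1,w_2$ be the weights of their edges. Replace these edges by $\{h_1,\bar h_2\}$ with weight $w_2+1$ and $\{h_2,\bar h_1\}$ with weight $w_1+1$.

A price vector for the new network is obtained by raising $p_{h_1}$ and $p_{h_2}$. Since these half-edges are full, $x$ remains optimal. The rounding is unchanged and the two cycles merge. The operation can be undone given $h_1,h_2$, and it multiplies probabilities by $d^2$.

On $\mathcal E$, each of the $N_j$ cycles has at least $2^j/(2R)$ full half-edges with a common value of $\lfloor p_h\rfloor$. So there are at least $(N_j^2/(2R)-N_j)4^j/(2R)^2$ choices of $(h_1,h_2)$. After the operation, $(h_1,h_2)$ is one of at most $4^{j+2}N_{j+1}$ pairs. Therefore
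\[
\E[N_j^2;\mathcal E]\le CR^3\,\E[N_j+N_{j+1}],
\]
and $\max_j\E N_j=O(R^3)$. The expected number of cycles is $O(R^3\log N)$, and Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rotate}]
If a path or cycle of $\Sy$ has fewer than $150$ vertices, delete it to obtain (a). Otherwise cut each of them into at least three segments of between $50$ and $100$ vertices. Call the segments and the uncovered vertices \emph{cells}. Contracting the cells turns $\Sy$ into a system $\Sy_0$, in which we mark the endpoint containing $v_0$.

A \emph{move} adds an unused edge from the marked endpoint $v$ to another cell $w$. If $w$ was uncovered, it becomes the marked endpoint. If $w$ was an endpoint, the rank drops. Otherwise we delete an edge $ww'$ of the system, choosing $w'$ towards $v$ when $v$ and $w$ are on the same path, and we mark $w'$. If $w'$ becomes isolated we discard it, and the rank drops. No move increases the rank.

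Cells are connected, so a system obtained in $O(\log N)$ moves lifts to a system close to $\Sy$, ending at any prescribed vertex of the marked cell. We may thus assume that no such sequence of moves lowers the rank. The cells containing the other endpoints are then never affected.

Let $S_t$ be the set of cells that can be marked after at most $t$ moves. Let $S_t^+$ consist of these cells and their neighbours in $\Sy_0$. During any $t$ moves, a cell $w\notin S_t^+$ keeps the edges it has in $\Sy_0$. Indeed, the first change at $w$ would mark $w$ or one of its neighbours in $\Sy_0$. If such a $w$ is adjacent to a cell of $S_t$, one more move shows that $w\in S^+_{t+1}$. Thus all neighbours of $S_t$ lie in $S_{t+1}^+$.

Let $X_t$ and $Z$ be the unions of the cells in $S_t$ and in $S^+_{t+1}$. Suppose that $|X_{t+1}|\le1.1|X_t|$. Then $|Z|\le5|X_{t+1}|\le5.5|X_t|$. In the subgraph induced on $Z$, the vertices of $X_t$ have degree at least $3$. All other vertices have degree at least $2$, except for the ends of segments and at most $0.1|X_t|$ uncovered vertices. Hence
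\[
\sum_{v\in Z}(\deg_Z(v)-2)\ge|X_t|-0.2|X_t|-\frac{2|Z|}{50}\ge0.1|Z|.
\]
So $Z$ spans at least $1.05|Z|$ edges, and $|Z|>\delta N$. It follows that $|X_t|$ grows by a factor $1.1$ at each step until it reaches $\delta N/6$. This gives (b).
\end{proof}

\section{The super-critical case}\label{S:sc}

In this section $G$ is an Erd\H{o}s--R\'enyi graph on $n$ vertices with mean degree tending to $c>1$. The network $G^*$ is $G$ with $\lfloor n^{1/4}\rfloor$ sinks added as in Lemma \ref{lem:moments}. By \eqref{eq:transfer},
\begin{equation}\label{eq:star}
\|M(G^*)-M(G)\|_2=O(n^{1/4}).
\end{equation}

\subsection{The concentration of the circumference}

For finitely many $z_j\in[-\infty,\infty)$, let $z_{(1)}\ge z_{(2)}$ be the two largest, with missing values read as $-\infty$. Put
\[
\mathcal R(z)=\min\big(1+z_{(1)},-z_{(2)}\big),\qquad\bar z_j=\mathcal R\big((z_i)_{i\ne j}\big).
\]
A single vertex with sinks of prices $\frac12+z_j$ has value $V=(1+z_{(1)}+z_{(2)})^+$, and
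\begin{equation}\label{eq:gap}
z_j+\bar z_j=(\text{best value of a state containing }j)-(\text{best value of a state avoiding }j).
\end{equation}
A law $\mu$ on $[-\infty,\infty)$ is a \emph{solution} if $\mathcal R(z)$ has law $\mu$ whenever $z$ is a Poisson process of intensity $c\mu$. The solution $\delta_{-\infty}$ is called \emph{trivial}. With $z',z''$ independent of law $\mu$, define
\[
\mathcal J(\mu)=\E(z'+z'')^+,\qquad\Be(\mu)=\E V-\frac c2\mathcal J(\mu).
\]

Attach further sinks of price zero to $G^*$, at independent uniform vertices $v_1,\dots,v_k$. For $I\subset\{1,\dots,k\}$, let $M(G^*)+U(I)$ be the optimal value when the sinks in $I$ are forced to be $1$ and the other new sinks to be $0$. We set $U(I)=-\infty$ if this is infeasible. The number $z(v_i)=\frac12+U(\{i\})$ is the \emph{message} of $v_i$. Let $\mu_n$ be the empirical law of the messages of all vertices. By Lemma \ref{lem:moments} the variables $U(I)^+$ have bounded moments, so $(\mu_n)$ is tight.

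\begin{lemma}[Additivity]\label{lem:add}
Suppose that $\mu_n$ converges in law to a random $\mu$ along a subsequence. Then, jointly, $(U(I))_I$ converges in law to $\big(\sum_{i\in I}(z_i-\frac12)\big)_I$, where given $\mu$ the $z_i$ are independent with law $\mu$.
\end{lemma}

\begin{proof}
Give the new sinks independent standard Gaussian prices $\pi_i$. By Lemma \ref{lem:extreme}(i), the optimal value is then $M(G^*)+\max_I(U(I)+\pi(I))$. All sinks, old and new, are exchangeable. By Lemma \ref{lem:extreme}(ii), deleting a given sink therefore changes the value of another given sink with probability $O(n^{-1/4})$. Deleting the new sinks one at a time, we see that w.h.p.\ the maximizer is $\{i:\pi_i+U(\{i\})>0\}$.

In any subsequential limit this identity holds almost surely, for almost every $\pi$. So the functions $\max_I(U(I)+\pi(I))$ and $\sum_i(\pi_i+U(\{i\}))^+$ have the same gradient. Both vanish for very negative $\pi$, so they are equal. The first function determines $U$, hence $U$ is additive. The messages are independent with law $\mu_n$ given $G^*$, which concludes the proof.
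\end{proof}

We will use the lemma through the following \emph{gluing rule}. Join a fixed forest on new vertices to $v_1,\dots,v_k$ by $k$ edges of weight one. By Lemma \ref{lem:extreme}(i), $G^*$ enters the new linear program only through the concave envelope of $U$. The increase of the optimal value is therefore the maximum of finitely many fixed affine functions of $U$ with non-negative coefficients, and so it is continuous in $U$. Its limit is the value of the forest in which the edge to $v_i$ is replaced by a sink of price $\frac12+z_i$. The same holds when some additional sinks have forced values. Likewise, every limit point of an optimal $x$ on the new edges is optimal for the limiting problem.

\begin{lemma}[Solutions and ladders]\label{lem:ladder}
A non-trivial solution gives mass $\rho$ to $\mathbb R$ and has exponential tails there. Each ladder $g$ defines a solution $\mu_g$ by $c\mu_g((t,\infty))=g_{\lfloor2t\rfloor}$, and
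\[
\Be(\mu_g)=\Psi_c(g),\qquad\mathcal J(\mu_g)=c^{-2}\sum_{j\ge0}g_jg_{-j-1}>0.
\]
Each non-trivial solution $\mu$ is determined by a family of ladders $g^s$, defined for almost every $s\in(0,\frac12)$. The numbers $\Be(\mu)$ and $\mathcal J(\mu)$ are the averages over $s$ of $\Psi_c(g^s)$ and $\mathcal J(\mu_{g^s})$.
\end{lemma}

\begin{lemma}[Upper bound]\label{lem:upper}
Every non-trivial solution satisfies $\limsup_n\E M(G)/n\le\Be(\mu)$.
\end{lemma}

\begin{lemma}[Equality]\label{lem:equal}
Suppose that, along a subsequence, $\E M(G)/n\to\ell$ and $\mu_n$ converges in law to $\mu$. Then almost surely $\mu$ is a solution and $\Be(\mu)=\ell$.
\end{lemma}

These lemmas are proved in Section \ref{S:lemmas3}.

\begin{proof}[Proof of Theorem \ref{thm:lln}]
Take a subsequence as in Lemma \ref{lem:equal}. Since $G$ has a cycle of linear length w.h.p.\ \cite{AKS}, we have $\ell>0$, and so $\mu$ is non-trivial. Thus $\ell$ is the average of the $\Psi_c(g^s)$. On the other hand, Lemma \ref{lem:upper} gives $\ell\le\Psi_c(g)$ for every ladder $g$. Hence $\ell$ is the minimum of $\Psi_c$, and almost every $g^s$ attains it. So $\E M(G)/n\to f(c)$, and we conclude by the variance bound and Theorem \ref{thm:approx}.
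\end{proof}

For $c\in\mathcal U$, let $\mu_c$ be the solution defined by the minimizing ladder. The proof has also shown that
\begin{equation}\label{eq:muc}
\mu_n\to\mu_c\quad\text{in probability, for }c\in\mathcal U.
\end{equation}

\subsection{The fluctuations of the circumference}

Let $c\in\mathcal U$ and let $T$ be a finite tree. Attach to each vertex of $T$ sinks of prices $\frac12+z$, where $z$ runs over an independent Poisson process of intensity $c\mu_c$ on $\mathbb R$. Let $T_S$ be the network that keeps all these sinks and only the edges in $S$. Define
\begin{equation}\label{eq:phi}
\varphi_c(T)=\sum_{S\subset E(T)}(-1)^{|T|-|S|}\,\E M(T_S).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:clt}(i) and (ii)]
Take $G=\mathcal G^{(n)}(c/n)$, with edge indicators $\omega_e$ of mean $r=1-\e^{-c/n}$. By Theorem \ref{thm:approx} and \eqref{eq:star}, it suffices to study $F=\E[M(G^*)\mid G]$. Let $D_eF$ be the difference between the values of $F$ with $e$ present and with $e$ absent, and let $D_S=\prod_{e\in S}D_e$. We have the orthogonal decomposition
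\begin{equation}\label{eq:walsh}
F-\E F=\sum_{S\ne\emptyset}u(S)\prod_{e\in S}(\omega_e-r),\qquad u(S)=\E D_SF.
\end{equation}
The coefficient $u(S)$ depends only on the isomorphism type of $S$. By Lemma \ref{lem:moments} it is bounded for each type, and
\[
\sum_S|S|\,u(S)^2\big(r(1-r)\big)^{|S|}=r(1-r)\sum_e\E(D_eF)^2\le Cn.
\]
This gives tightness. It also shows that the terms with $|S|>k$ have total variance at most $Cn/k$.

By the gluing rule, every subsequential limit of $u(e)$, for a single edge $e$, has the form $\E\mathcal J(\mu)$ with $\mu$ a non-trivial solution. Thus $\liminf u(e)>0$. The covariance of $F/\sqrt n$ with the normalized number of edges, which has a bounded fourth moment, is therefore bounded below. This proves (i).

Now let $c\in\mathcal U$. Fix a copy of a tree $T$, and let $Y=\E[D_TF\mid G-V(T)]$. We claim that $Y\to\varphi_c(T)$ in $L^2$. W.h.p.\ no sink lies on $T$, and the vertices of $T$ are joined to asymptotically independent Poisson$(c)$ numbers of uniform vertices of $G^*-V(T)$. Apply the gluing rule and \eqref{eq:muc} to this network, with two independent samples of the joining edges. With the moment bounds, this shows that the first two moments of $\E[D_TM(G^*)\mid G^*-V(T)]$ tend to $\varphi_c(T)$ and $\varphi_c(T)^2$. Averaging over the sinks proves the claim. In particular $u(T)\to\varphi_c(T)$.

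The terms of \eqref{eq:walsh} of a given type $H$, with $v(H)$ vertices and $|H|$ edges, have variance of order $u(H)^2n^{v(H)-|H|}$. If no component of $H$ is a tree, this is $O(1)$. Suppose that $H$ is the disjoint union of a tree $T$ and a non-empty graph $H'$. Then $u(H)$ is the coefficient of each copy of $H'$ in the decomposition of $Y$. Hence
\[
u(H)^2n^{v(H')-|H'|}\le C\operatorname{Var}Y=o(1),
\]
and the variance of the terms of type $H$ is $o(n)$. Only the trees remain. So in $L^2$, as $n\to\infty$ and then $k\to\infty$,
\[
\frac{F-\E F}{\sqrt n}-\sum_{|T|\le k}\varphi_c(T)Z_T(c)\to0,\qquad\text{where } Z_T(c)=\frac1{\sqrt n}\sum_{S\cong T}\prod_{e\in S}(\omega_e-r).
\]

The limit of the $Z_T$ is classical \cite{Janson}, and we recall the argument. A joint cumulant of the products above, taken at any times, vanishes unless the union of their edge sets is connected. It is $O(n^{-m})$ if this union has $m$ edges. A connected union has at most $m+1$ vertices, so the cumulants of order $j$ of the $Z_T$ are $O(n^{1-j/2})$. Different trees are uncorrelated, and $\operatorname{Cov}(Z_T(c),Z_T(c'))\to(c\wedge c')^{|T|}/\operatorname{aut}(T)$. This proves (ii).
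\end{proof}

\subsection{Proof of Lemmas \ref{lem:ladder}, \ref{lem:upper} and \ref{lem:equal}}\label{S:lemmas3}

\begin{proof}[Proof of Lemma \ref{lem:ladder}]
The mass $\theta=\mu(\mathbb R)$ satisfies $\theta=1-\e^{-c\theta}$, so $\theta=\rho$. Let $H(t)=c\mu((t,\infty))$. Outside a countable set of $t$, the fixed point equation reads $H(t)=c\,\PP(z_{(1)}>t-1,\ z_{(2)}<-t)$. For $t>1/2$, evaluating it at $t$ and at $1-t$ gives
\[
H(t)=cH(t-1)\e^{-H(-t)},\qquad H(1-t)=c\big(\chi(H(t-1))-\e^{-H(-t)}\big).
\]
So $\mu$ is a solution if and only if $\Theta(H(-s),H(s))=(H(-s-1),H(s+1))$ for almost every $s>-1/2$. It follows that $\mu_g$ is a solution. It also follows that $g^s_{2i}=H(i+s)$, $g^s_{2i-1}=H(i-s)$ defines a ladder.

In the coordinate $y=\lambda-a$, the map \eqref{eq:map} becomes
\begin{equation}\label{eq:mapy}
b'=d\,\e^{y'}b,\qquad y=c(1-\chi(b))+d(\e^{y'}-1).
\end{equation}
Since $d<1$, along a monotone orbit tending to $(\lambda,0)$ the coordinate $b$ decays geometrically and $y=O(b^2)$. This gives the exponential tails. Also $b>0$ along a ladder, since otherwise $y$ and $b$ would vanish along one of its two orbits, which is incompatible with the other orbit and monotonicity.

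Finally, $\mathcal J(\mu)=c^{-2}\int H(t)H(-t)\,dt$ and
\[
\E V=\int\PP\big(z_{(1)}>t-1,\ z_{(2)}>-t\big)\,dt=\int\Big(1-\e^{-H(t-1)}-\frac{H(t)}c\Big)dt.
\]
The last integral equals $\rho+\int(1-\e^{-H(t)}-H(t)/c)\,dt$. The stated formulas follow.
\end{proof}

\begin{remark}
Pairing $t$ with $1-t$ in the first integral for $\E V$ gives a second expression for $\Psi_c$. Let $K(u,w)=\int_0^u\chi-u\e^{-w}$. For an orbit $(a_i,b_i)_{i\ge0}$ of $\Theta$ tending to $(\lambda,0)$, put
\[
A(a_0,b_0)=\sum_{i\ge0}\big(cK(b_i,a_{i+1})-a_{i+1}b_{i+1}\big).
\]
Then
\begin{equation}\label{eq:action}
2c\,\Psi_c(g)=A(g_0,g_{-1})+A(g_{-1},g_0)-g_0g_{-1}.
\end{equation}
By \eqref{eq:map}, the gradient of $cK$ at $(b_i,a_{i+1})$ is $(a_i,b_{i+1})$. So along a smooth family of such orbits the differential telescopes to $\mathrm dA=a_0\,\mathrm db_0$.
\end{remark}

\begin{proof}[Proof of Lemma \ref{lem:upper}]
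We begin with an inequality at a single vertex. For a state $I$, let $\operatorname{val}(I)=\sum_{j\in I}(\frac12+z_j)$ and assume that it is finite. Let $l_j$ be $V$ minus the best value of a state that agrees with $I$ at $j$. We claim that
\[
\sum_jl_j\le2(V-\operatorname{val}(I)).
\]
If $I^*$ is an optimal state, then $l_j=0$ outside $I\triangle I^*$, so the claim is clear when $|I\triangle I^*|\le2$. Otherwise, say $I=\{1,2\}$ and $I^*=\{3,4\}$. We then bound $l_1,l_4$ using the state $\{1,3\}$, and $l_2,l_3$ using the state $\{2,4\}$.

By \eqref{eq:gap}, $l_j=(z_j+\bar z_j)^+-(z_j+\bar z_j)\mathbf 1_{j\in I}$. So every convex combination $x$ of such states satisfies
\begin{equation}\label{eq:vertex}
\frac12\sum_jx_j+\frac12\sum_jx_j(z_j-\bar z_j)\le V-\frac12\sum_j(z_j+\bar z_j)^+.
\end{equation}

Take a subsequential local weak limit of $G$ marked with an optimal $x$. It is a Poisson$(c)$ Galton--Watson tree with a feasible $x$, and it is unimodular \cite{AL}. Since $\mu$ is a solution, Kolmogorov's theorem provides messages of law $\mu$ pointing towards the root and satisfying the recursion $\mathcal R$. The recursion then defines the messages pointing away from the root. Seen from an edge, the two sides are independent and identically distributed, so this marked tree is unimodular too. We couple the two sets of marks conditionally independently given the tree, with independent uniform labels on its vertices. The coupling is again unimodular.

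Almost surely a message is finite exactly when it comes from an infinite subtree, because $\mu(\mathbb R)=\rho$. Also, $x$ vanishes on an edge unless both of its sides are infinite. So \eqref{eq:vertex} applies at the root, with $z_j$ the incoming and $\bar z_j$ the outgoing messages, and all terms are integrable. By mass transport, the second sum has mean zero. The first term has mean $\lim\E M(G)/n$, and the right-hand side has mean $\Be(\mu)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:equal}]
Add to $G^*$ a vertex $o$, joined to each other vertex with the edge probability of $G$. Up to $o(1)$ in total variation, the result $G^+$ is an exchangeable network in which $o$ is a uniform vertex. Take further independent uniform vertices, and let $\zeta_1,\zeta_2,\dots$ be their messages in $G^+$.

By the gluing rule, in the limit and given $\mu$, the $\zeta_i$ are independent with law $\mu$. The message of $o$ is $\mathcal R(z)$, for an independent Poisson process $z$ of intensity $c\mu$. The sequence $(\mathcal R(z),\zeta_1,\zeta_2,\dots)$ is exchangeable and $(\zeta_i)$ determines $\mu$. Hence $\mathcal R(z)$ has conditional law $\mu$, which means that $\mu$ is a solution.

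Let $x$ be optimal in $G^+$. To the $j$th edge $e$ at $o$ attach a triple: the value $x_e$, the message of the other endpoint in $G^+-e$, and the message of $o$ in $G^+-e$. By the gluing rule, along a further subsequence these triples converge to $(x_j,z_j,\bar z_j)$, where $(x_j)$ is optimal for the prices $\frac12+z_j$. Thus
\[
V=\sum_jx_j\big(\tfrac12+z_j\big),\qquad x_j(z_j+\bar z_j)=(z_j+\bar z_j)^+,
\]
the second identity coming from \eqref{eq:gap}.

Before the limit, the expected sum over $j$ of a bounded function of the triples and of the $\zeta_i$ is unchanged when the two messages are interchanged, because $o$ is uniform. This symmetry passes to the limit, where it holds conditionally on $\mu$. In the same way, the concentration of $M(G^+)/n$ gives $\E[\frac12\sum_jx_j\mid\mu]=\ell$. Since $x_j|z_j|\le z_j^++\bar z_j^+$ is integrable, we obtain
\[
\E[V\mid\mu]=\ell+\frac12\,\E\Big[\sum_jx_j(z_j+\bar z_j)\,\Big|\,\mu\Big]=\ell+\frac c2\mathcal J(\mu).\qedhere
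\]
\end{proof}

\section{The barely super-critical case}\label{S:bsc}

\subsection{The ladders near the critical point}

Let $c=1+\epsilon$, so that $d=1-\epsilon+O(\epsilon^2)$ and $\lambda=2\epsilon+O(\epsilon^2)$.

\begin{lemma}[Convergence to an ellipse]\label{lem:ellipse}
For small $\epsilon$ there is an entire map $\gamma_\epsilon:\mathbb C\to\mathbb C^2$, real on $\mathbb R$, such that $\Theta^{-1}(\epsilon\gamma_\epsilon(d\tau))=\epsilon\gamma_\epsilon(\tau)$ and, uniformly on $|\tau|\le3$,
\[
\gamma_\epsilon(\tau)\xrightarrow[\epsilon\to0]{}\gamma(\tau)=\Big(\frac{24}{12+\tau^2},\frac{12\tau}{12+\tau^2}\Big).
\]
Each of the two orbits of any ladder equals $(\epsilon\gamma_\epsilon(d^i\tau))_{i\ge0}$ for some $\tau=2+o(1)$, uniformly over ladders.
\end{lemma}

\begin{proof}
Consider the equations
\[
b_i=\epsilon\tau d^i\exp\Big(-\sum_{j>i}y_j\Big),\qquad y_i=\sum_{j\ge i}d^{j-i}\Big(c(1-\chi(b_j))+d(\e^{y_{j+1}}-1-y_{j+1})\Big),
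\]
whose solutions satisfy \eqref{eq:mapy}. Use the norm $\|y\|=\sup_{i\ge0}|y_i|/(\epsilon d^{2i})$. For $|\tau|\le r$ and $\|y\|\le r$, the right-hand side of the second equation has norm $O(|\tau|^2+\|y\|^2)$ and Lipschitz constant $O(r)$ in $y$, uniformly in $\epsilon$. For a small fixed $r$ there is thus a unique fixed point. It is analytic in $\tau$ and satisfies $\|y\|=O(|\tau|^2)$.

Put $\gamma_\epsilon(\tau)=(\lambda-y_0,b_0)/\epsilon$. By uniqueness, shifting the index replaces $\tau$ by $d\tau$. This gives the functional equation, which extends $\gamma_\epsilon$ to $\mathbb C$ because $\Theta^{-1}$ is entire.

In the coordinates $(\alpha,\beta)=(a,b)/\epsilon$ we have $\Theta^{-1}=\mathrm{id}-\epsilon\mathcal X+O(\epsilon^2)$ locally uniformly, where
\[
\mathcal X(\alpha,\beta)=\big(\tfrac12\alpha^2-\alpha+\tfrac12\beta^2,\ \beta(1-\alpha)\big).
\]
Any limit $\gamma$ of $\gamma_\epsilon$ on $|\tau|<r$ therefore solves $-\tau\gamma'=\mathcal X(\gamma)$, with $\gamma(\tau)=(2,\tau)+O(\tau^2)$. These conditions determine the Taylor series of $\gamma$, and the stated function satisfies them. Its poles lie outside the disc $|\tau|\le3$. The convergence extends to this disc by the convergence of Euler's scheme along rays.

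Along an orbit of a ladder, \eqref{eq:mapy} shows that $y_i=O(b_i^2)$ and that $b_i/d^i$ has a positive limit. A sufficiently shifted orbit is thus the fixed point above. So the orbit is $(\epsilon\gamma_\epsilon(d^i\tau))_{i\geq0}$ for some $\tau>0$. Its points with $i\ge1$ have $\alpha\ge\beta$, whereas $\alpha<\beta$ on $\gamma((2,3])$. Hence $\tau\le2+o(1)$. Moreover $d\,g_{-1}\le g_1\le g_0\le g_{-1}$, so the initial point has $|\alpha-\beta|=O(\epsilon)$. This forces $\tau=2+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}(iii) for $c$ close to $1$]
The limit curve lies on the ellipse $3\alpha^2-6\alpha+\beta^2=0$, and $\gamma(2)=(\frac32,\frac32)$. Put $u=\alpha+\beta$ and $v=\beta-\alpha$. Near $\tau=2$, the curve $\gamma_\epsilon$ is a graph $u=h_\epsilon(v)$. The functions $h_\epsilon$ converge, with all their derivatives, to the solution
\[
h(v)=3-\frac{v^2}3-\frac{v^3}9+O(v^4)
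\]
of $u^2-uv+v^2-3u+3v=0$.

A ladder is determined by $v=(g_{-1}-g_0)/\epsilon\ge0$, which is a zero close to $0$ of the odd function $h_\epsilon(v)-h_\epsilon(-v)$. For small $\epsilon$, the third derivative of this function does not vanish on a fixed neighbourhood of $0$. So it has at most one positive zero $v_*$ there, and there are at most two ladders. If there are two, then \eqref{eq:action} and $\mathrm d(A-\frac12ab)=\frac{\epsilon^2}4(u\,\mathrm dv-v\,\mathrm du)$ show that their values of $2c\Psi_c$ differ by
\[
\frac{\epsilon^2}2\int_0^{v_*}\big(h_\epsilon(v)-h_\epsilon(-v)\big)\,dv\ne0.\qedhere
\]
\end{proof}

\subsection{The concentration of the circumference}

\begin{proof}[Proof of Theorem \ref{thm:barely}]
By Lemmas \ref{lem:ladder} and \ref{lem:ellipse}, uniformly over ladders,
\[
\mathcal J(\mu_g)\sim2\epsilon\int_0^2\frac{24\cdot12\tau}{(12+\tau^2)^2}\,\frac{\mathrm d\tau}\tau=2\epsilon\Big(\frac32+\frac\pi{\sqrt3}\Big)=4\kappa\epsilon.
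\]
With $F$ as in \eqref{eq:walsh}, the derivative of $\E F/n$ in $c$ is $(\frac12+o(1))u(e)$, and it is locally bounded uniformly in $n$. Its subsequential limits are averages of values $\frac12\mathcal J(\mu_g)$, and so they equal $(2\kappa+o(1))\epsilon$. We integrate this using Fatou's lemma. Since $0\le f(c)\le\rho(c)\to0$ as $c\downarrow1$, we obtain $f(1+\epsilon)\sim\kappa\epsilon^2$.

To let $\epsilon$ depend on $n$, we compare both situations with one reference model. Let $\K^{3}$ be the cubic configuration multigraph on $N$ vertices, with independent standard exponential weights $E_e$. Let $m_N$ be a median of $M(\K^3)/N$. Then $M(\K^3)/N-m_N\to0$ in probability. To see this, cap the weights at $N^{0.1}$ and restrict \eqref{eq:dual} to $|p_h-w_e/2|\le N^{0.1}$. By Lemma \ref{lem:prices}, w.h.p.\ this does not change the value. The modified value changes by $O(N^{0.1})$ when one weight is resampled or two edges are switched, so Azuma's inequality applies.

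Fix $\theta\in(0,1)$. Let $\K$ be a random kernel whose degree sequence agrees with that of $\K^3$, apart from vertices carrying at most $\theta N$ half-edges in total. Suppose also that $\sigma=\log(1/d)\le\theta$. Inserting and removing half-edges by switchings, we can couple $\K$ and $\K^3$ so that they differ in $O(\theta N)$ edges. On the common edges we take $\ell_e=\lceil E_e/\sigma\rceil$. Apply \eqref{eq:transfer} in both directions, with the Cauchy--Schwarz inequality and Lemma \ref{lem:prices} for the weights $\sigma\ell_e$ and $E_e$. This gives, w.h.p.,
\begin{equation}\label{eq:compare}
|\sigma M(\K)/N-m_N|\le C\sqrt\theta,
\end{equation}
where $C$ depends only on $C_0$.

Take first a small fixed $\epsilon$ and $n=\lfloor3N/(4\epsilon^3)\rfloor$. W.h.p.\ the kernel of \cite{DLP} satisfies these assumptions with $\theta=O(\epsilon)$, with $\sigma=\epsilon+O(\epsilon^2)$ and with an absolute $C_0$. By \eqref{eq:compare} and the convergence $M_n(c)/n\to f(c)$,
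\[
\limsup_{N}\Big|m_N-\frac{3\sigma f(1+\epsilon)}{4\epsilon^3}\Big|=O(\sqrt\epsilon).
\]
Letting $\epsilon\to0$ gives $m_N\to3\kappa/4$.

Now take $\epsilon=\epsilon_n$ and an even $N\sim\frac43\epsilon_n^3n$. The kernel $\K$ of \cite{DKLP} satisfies the assumptions w.h.p.\ for every fixed $\theta$, and $\sigma\sim\epsilon_n$. Hence $M(\K)/(\epsilon_n^2n)\to\kappa$ in probability.

It remains to compare $L(\K)$ with $M(\K)$. Write $\ell_e=\lceil E_e/\sigma\rceil$ for all edges of $\K$. Replacing the weights $\sigma\ell_e$ by $\theta\lceil E_e/\theta\rceil$ changes both $L$ and $M$ by $O(\theta N)$. Proposition \ref{prop:kernel} applies to the new weights, with $d=\e^{-\theta}$. Thus w.h.p.\ $\sigma(M(\K)-L(\K))=O(\theta N)$, for every fixed $\theta$. Finally, w.h.p.\ the other components have at most one cycle, and their cycles have length $O_{\PP}(1/\epsilon_n)=o_{\PP}(\epsilon_n^2n)$ \cite{Luczak}.
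\end{proof}

\appendix
\section{Proof of Theorem \ref{thm:clt}(iii) for $c\ge6$}

We use repeatedly that $t\chi(t)$ is decreasing for $t\ge1.62$. Let $g$ be a ladder.

\emph{Step 1: localization.} We claim that
\begin{equation}\label{eq:loc}
g_{-j-1}\ge0.98c\qquad\text{and}\qquad g_j\le c\chi(0.98c)
\end{equation}
for all $j\ge1$, and also for $j=0$ if $g_0<g_{-1}$. This holds for large $j$, since $\rho>0.98$, and we argue by downward induction. Let $u=g_j$ and $w=g_{-j-1}$, so that $u\le w$. Then $w=c\chi(u)-r$, where $r=c\e^{-g_{-j-3}}\le6\e^{-5.88}<0.02$.

If $j\ge1$, then $u=cg_{j-2}\e^{-w}\le cw\e^{-w}$, and so $u\chi(u)\le(w+r)w\e^{-w}<w\chi(w)$. If $j=0$ and $u<w$, then $u=c\chi(w)-r'$ with $r'=c\e^{-g_{-2}}\ge r$. Thus $(u+r')\chi(u)=(w+r)\chi(w)$, and again $u\chi(u)<w\chi(w)$.

In both cases it follows that $u<1.62$. We now alternate the bounds $w\ge c\chi(u)-0.02$ and $u\le c\chi(w)$, for which $c=6$ is the worst case:
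\[
w\ge0.515c,\quad u\le1.12,\quad w\ge0.688c,\quad u\le0.5,\quad w\ge0.9c,\quad u\le0.18,\quad w\ge0.98c.
\]
This proves \eqref{eq:loc}.

\emph{Step 2: at most one ladder has $g_0<g_{-1}$.} The ladder equations are
\[
g_j=cg_{j-2}\e^{-g_{-j-1}}\quad(j\ge1),\qquad g_j=c\big(\chi(g_{-j-1})-\e^{-g_{j-2}}\big)\quad(j\le0).
\]
Consider the convex set of sequences in $[0,c]$ that satisfy \eqref{eq:loc} for all $j\ge0$. On this set, the moduli of the two partial derivatives of the $j$th right-hand side sum to at most $c(1+c)\e^{-0.98c}<0.12$ for $j\ge0$, and to at most $c^2\chi(0.98c)+0.02<0.72$ for $j<0$. The equations therefore contract the supremum distance, and they have at most one solution in the set.

\emph{Step 3: a ladder with $g_0=g_{-1}=b$ is not a minimizer.} Here $c\chi(b)-0.02\le b\le c\chi(b)$, which gives $2.15\le b\le0.37c$. The $i$th term of $A$ equals $c\big(\int_0^{b_i}\chi-b_i\chi(a_{i+1})\big)$, which is non-negative because $b_i\le a_{i+1}$. Keeping only the first term in \eqref{eq:action}, we get
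\[
\Psi_c(g)\ge2-(2+b)\e^{-b}-b\chi(0.98c)-\tfrac12b\chi(b)\ge2-0.484-0.043-0.395>1\ge f(c).
\]
The minimum is attained, so it is attained by exactly one ladder.\qed

\begin{thebibliography}{99}
\small
\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, \emph{The longest path in a random graph}, Combinatorica 1 (1981).
\bibitem{Aldous} D. Aldous, \emph{The $\zeta(2)$ limit in the random assignment problem}, Random Structures Algorithms 18 (2001).
\bibitem{AL} D. Aldous and R. Lyons, \emph{Processes on unimodular random networks}, Electron. J. Probab. 12 (2007).
\bibitem{An22} M. Anastos, \emph{An improved lower bound on the length of the longest cycle in random graphs}, arXiv preprint (2022).
\bibitem{An23} M. Anastos, \emph{A note on long cycles in sparse random graphs}, Electron. J. Combin. 30 (2023).
\bibitem{AEKP} M. Anastos, J. Erde, M. Kang and V. Pfenninger, \emph{The law of the circumference of sparse binomial random graphs}, arXiv preprint (2025).
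\bibitem{AF} M. Anastos and A. Frieze, \emph{A scaling limit for the length of the longest cycle in a sparse random graph}, J. Combin. Theory Ser. B 148 (2021).
\bibitem{BLS} C. Bordenave, M. Lelarge and J. Salez, \emph{Matchings on infinite graphs}, Probab. Theory Related Fields 157 (2013).
\bibitem{Cao} S. Cao, \emph{Central limit theorems for combinatorial optimization problems on sparse Erd\H{o}s--R\'enyi graphs}, Ann. Appl. Probab. 31 (2021).
\bibitem{CLL} J. Corujo, S. Lemaire and V. Limic, \emph{A novel approach to the giant component fluctuations}, arXiv:2412.06995.
\bibitem{DKLP} J. Ding, J. H. Kim, E. Lubetzky and Y. Peres, \emph{Anatomy of a young giant component in the random graph}, Random Structures Algorithms 39 (2011).
\bibitem{DLP} J. Ding, E. Lubetzky and Y. Peres, \emph{Anatomy of the giant component: the strictly supercritical regime}, European J. Combin. 35 (2014).
\bibitem{EFL} N. Enriquez, G. Faraud and S. Lemaire, \emph{The process of fluctuations of the giant component of an Erd\H{o}s--R\'enyi graph}, arXiv preprint (2023).
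\bibitem{Frieze86} A. Frieze, \emph{On large matchings and cycles in sparse random graphs}, Discrete Math. 59 (1986).
\bibitem{Frieze04} A. Frieze, \emph{On random symmetric travelling salesman problems}, Math. Oper. Res. 29 (2004).
\bibitem{vdH} R. van der Hofstad, \emph{Random Graphs and Complex Networks}, Vol. 2, Cambridge University Press, 2024.
\bibitem{Janson} S. Janson, \emph{Orthogonal decompositions and functional limit theorems for random graph statistics}, Mem. Amer. Math. Soc. 111 (1994).
\bibitem{Karp} R. M. Karp, \emph{A patching algorithm for the nonsymmetric traveling-salesman problem}, SIAM J. Comput. 8 (1979).
\bibitem{KW} G. Kemkes and N. Wormald, \emph{An improved upper bound on the length of the longest cycle of a supercritical random graph}, SIAM J. Discrete Math. 27 (2013).
\bibitem{Luczak} T. {\L}uczak, \emph{Cycles in a random graph near the critical point}, Random Structures Algorithms 2 (1991).
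\bibitem{MS} E. Marinari and G. Semerjian, \emph{On the number of circuits in random graphs}, J. Stat. Mech. (2006).
\bibitem{Montanari} A. Montanari, \emph{Estimating random variables from random sparse observations}, European Trans. Telecommun. 19 (2008).
\bibitem{Posa} L. P\'osa, \emph{Hamiltonian circuits in random graphs}, Discrete Math. 14 (1976).
\end{thebibliography}

\end{document}
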